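\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage{enumerate}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Cotlar Identities and Birational Actions of Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

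\begin{document}\maketitle

\begin{abstract}
We prove Zimmer's conjecture for birational actions in its rank form. If a lattice in a simple Lie group of real rank $r\geq 2$ acts birationally, with infinite image, on an algebraic variety $X$, then $\dim X\geq r$. In case of equality, the action is conjugate to a linear action on projective space. The lattice may be cocompact, and the ground field may have any characteristic. The proof rests on a Cotlar identity for intersection numbers. It yields an extension of Kazhdan's theorem to kernels of several variables, from which we deduce that the degrees are bounded whenever $\dim X\leq r$.
\end{abstract}

\section{Introduction}

Lattices in simple Lie groups of higher rank have very few linear representations, by Margulis's superrigidity theorem \cite{Mar}. Zimmer conjectured that they also have very few non linear actions in low dimension. For instance, a lattice in $\SL_n(\R)$, $n\geq 3$, should act through a finite group on any compact manifold of dimension less than $n-1$. For smooth actions, this was proved by Brown, Fisher and Hurtado in a series of papers starting with \cite{BFH}.

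This article concerns the same question for the group $\Bir(X)$ of birational transformations of an algebraic variety $X$. The basic example is the Cremona group $\Bir(\PP^d)$. It contains $\PGL_{d+1}$, whose elements have degree one. It also contains the monomial maps
$$(x_1,\dots,x_d)\mapsto \Big(\prod_j x_j^{a_{1j}},\dots,\prod_j x_j^{a_{dj}}\Big),\qquad (a_{ij})\in \SL_d(\Z),$$
whose degrees are unbounded. The birational Zimmer conjecture predicts that a lattice of real rank $r\geq 2$ can act on $X$ with infinite image only if
\begin{equation}\label{zimmer}
\dim X\geq r .
\end{equation}
Birational maps have indeterminacy points, so the results on diffeomorphisms do not apply.

For automorphisms of compact K\"ahler manifolds, \eqref{zimmer} is due to Cantat \cite{Can04}, and the case of equality to Cantat and Zeghib \cite{CZ}. Birational actions on surfaces were treated by D\'eserti \cite{Des} for $\SL_3(\Z)$ and by Cantat \cite{Can11} for Kazhdan groups. In higher dimension, the closest result is that of Cantat and Xie \cite{CX}. In characteristic zero, they proved the conjecture for finite index subgroups of $\SL_n(\Z)$ and, more generally, for non cocompact arithmetic lattices. Their method is $p$-adic and depends on the congruence subgroup property. It leaves aside general cocompact lattices, as well as fields of positive characteristic. Regularization theorems for Kazhdan groups were obtained in \cite{CC} and \cite{LU}, but they give no bound on degrees. To our knowledge, the conjecture for general cocompact lattices was open already for threefolds.

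The main result of this article (Theorem \ref{main}) is that \eqref{zimmer} holds for every lattice in a connected simple Lie group with finite center and real rank $r\geq2$, over every algebraically closed field. Equality occurs only in characteristic zero, for actions conjugate to linear actions on $\PP^r$. The essential step (Corollary \ref{degree}) says that the degrees are bounded as soon as $\dim X\leq r$. The monomial maps show that this range cannot be enlarged in general. For lattices in $\SO(r,r)$ we obtain the optimal bound $\dim X\geq 2r-2$ (Corollary \ref{orth}).

The method comes from non commutative harmonic analysis. In their work on free Hilbert transforms \cite{MR}, Mei and Ricard found the following version of Cotlar's identity, valid up to a term in the amalgamated subalgebra:
\begin{equation}\label{MR}
H(x)H(x)^*=H\big(xH^{op}(x^*)\big)+H^{op}\big(H(x)x^*\big)-H^{op}H(xx^*).
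\end{equation}
On a group, \eqref{MR} is a statement about triangles. A product of symbols attached to one vertex is rewritten in terms of the other two vertices. One can therefore square the quantity to be estimated, change the vertex, and repeat, until only an $L^2$ estimate is needed. Other identities of this kind, for groups acting on tree-like structures, are given in \cite{GPX}.

We observe that intersection numbers provide such an identity. Let $L$ be an ample divisor on $X$, let $d=\dim X$ and $t>0$, and put
$$K(f_1,\dots,f_d)=(f_{1*}L\cdots f_{d*}L)^{-t},\qquad f_i\in\Bir(X),$$
where the product is computed on a common model. By the Hodge index theorem, $K$ is a scalar product in any two of its variables when the others are frozen. Comparing two choices of the pair gives a Cotlar formula with Hilbert space valued symbols, see \eqref{cotlar}. After $d-2$ squarings, we are left with an $L^2$ estimate for the Radon transform in the plane.

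The outcome is a H\"older estimate for $K$. We turn it into rigidity by a walk in the Weyl chamber. This part follows the scheme invented by V.~Lafforgue for strong property (T) \cite{Laf}, and developed for multipliers in \cite{LdlS} and \cite{dLdlS}; see \cite{dlS} for a recent account. The abstract statement we obtain (Theorem \ref{Td}) is that invariant hyperbolic kernels of $d$ variables are bounded on lattices of rank at least $d$. For $d=2$, this is the consequence of Kazhdan's property (T) used in \cite{Can11}.

Section 2 contains the notation and the results we quote. The Cotlar formula and the H\"older estimate are proved in Section 3.1, and applied to split Lie groups in Section 3.2. Section 4.1 passes to lattices. Section 4.2 treats birational actions.

\section{Notations and preliminaries}

Let $d\geq 2$ and let $\Omega$ be a set. A \emph{$d$-kernel} on $\Omega$ is a symmetric function $K:\Omega^d\to[0,1]$ such that $(a,b)\mapsto K(a,b,c)$ is positive semidefinite for every $c\in\Omega^{d-2}$. For each $c$ there is then a map $u_c$ from $\Omega$ to a real Hilbert space with
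\begin{equation}\label{gram}
K(a,b,c)=\langle u_c(a),u_c(b)\rangle,\qquad \|u_c(a)\|\leq 1 .
\end{equation}

We call a symmetric function $D:\Omega^d\to[1,\infty)$ a \emph{hyperbolic kernel} if
\begin{equation}\label{kappa}
\kappa(a,b)=1-\frac{D(a,b,c)\,D(o,o,c)}{D(a,o,c)\,D(b,o,c)}
\end{equation}
is positive semidefinite for every $o\in\Omega$ and $c\in\Omega^{d-2}$. For $d=2$ these are, up to normalization, the kernels of hyperbolic type of Monod and Py \cite{MP}. When $\Omega$ is a group, \emph{invariant} means invariant under simultaneous left translation of all the variables.

The first part of the next lemma goes back to Faraut and Harzallah \cite{FH}. For intersection numbers, the second is a weak form of Siu's inequality, see \cite{Dang}.

\begin{lemma}\label{hyp}
Let $D$ be a hyperbolic kernel of $d$ variables.
\begin{enumerate}[(i)]
\item $D^{-t}$ is a $d$-kernel for every $t>0$.
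\item The formula $\dist(a,b)=\sup_{c\in\Omega^{d-1}}|\log D(a,c)-\log D(b,c)|$ defines a pseudo-metric on $\Omega$, and
$$\dist(a,b)\leq (d-1)\log 2+\max\{\log D(a,b,\dots,b),\ \log D(b,a,\dots,a)\}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\kappa(a,a)<1$, the Cauchy--Schwarz inequality gives $|\kappa|<1$. We have
$$D(a,b,c)^{-t}=D(o,o,c)^t\,D(a,o,c)^{-t}D(b,o,c)^{-t}\,(1-\kappa(a,b))^{-t}.$$
The Taylor coefficients of $(1-x)^{-t}$ are positive, so (i) follows from Schur's product theorem.

The inequality $\kappa(a,a')>-1$, with $o=b$, reads
$$\frac{D(a,a',c)}{D(b,a',c)}\leq 2\,\frac{D(a,b,c)}{D(b,b,c)}.$$
Using it $d-1$ times, we get $D(a,c)/D(b,c)\leq 2^{d-1}D(a,b,\dots,b)$ for all $c\in\Omega^{d-1}$, because $D(b,\dots,b)\geq1$. Exchanging $a$ and $b$ gives (ii).
\end{proof}

Varieties are irreducible and defined over an algebraically closed field $\kk$. Since we study $\Bir(X)$, we may assume that $X$ is normal and projective. Let $d=\dim X$ and fix a very ample divisor $L$. Given $f_1,\dots,f_d\in\Bir(X)$, choose a normal projective variety $Y$ and a birational morphism $p:Y\to X$ such that all $q_i=f_i^{-1}\circ p$ are morphisms. Put
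$$D_X(f_1,\dots,f_d)=(q_1^*L\cdots q_d^*L).$$
By the projection formula, this number does not depend on $Y$. The usual \emph{degree} of $f$ with respect to $L$ is $\deg f=D_X(f^{-1},e,\dots,e)$. The next lemma is a restatement of the Hodge index theorem, which is also the basis of the study of degrees in \cite{DF}.

\begin{lemma}\label{hodge}
If $d\geq2$, then $D_X$ is an invariant hyperbolic kernel on $\Bir(X)$.
\end{lemma}
\begin{proof}
Symmetry is clear. For $f\in\Bir(X)$, we may choose $Y$ so that $f\circ p$ is also a morphism. Computing $D_X(ff_1,\dots,ff_d)$ with $f\circ p$ in place of $p$ leads to the same maps $q_i$. This proves invariance. The divisors $q_i^*L$ are nef, so the Khovanskii--Teissier inequality \cite[\S1.6]{Laz} gives $D_X\geq (L^d)\geq 1$.

If $L_3,\dots,L_d$ are nef divisors on $Y$, the form $B(A,A')=(A\cdot A'\cdot L_3\cdots L_d)$ on real Cartier divisors has at most one positive square. Indeed, by continuity and homogeneity we may assume that the $L_i$ are very ample. By Bertini's theorem they cut out an irreducible surface, and we apply the Hodge index theorem to a desingularization of it. Consequently, if $B(O,O)>0$, then $B$ is negative semidefinite on the orthogonal of $O$. Equivalently, $B(A,O)B(A',O)-B(A,A')B(O,O)$ is positive semidefinite in $(A,A')$. Any finite subset of $\Bir(X)$ is resolved on a common $Y$, so \eqref{kappa} is positive semidefinite.
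\end{proof}

Throughout, $G$ is a connected simple real Lie group with finite center, $\g$ is its Lie algebra, $r\geq2$ is its real rank, and $\Gamma$ is a lattice in $G$. We will use the following classical results.

\begin{enumerate}[(A)]
\item (Borel--Tits \cite[Th\'eor\`eme 7.2]{BT}) $\g$ contains a split simple subalgebra of rank $r$.
\item (Moore \cite{Moo}) A one-parameter subgroup of $G$ which is not relatively compact acts ergodically on $\Gamma\backslash G$.
\item (Kazhdan, Margulis \cite[Chapters III and IX]{Mar}) Finite index subgroups of $\Gamma$ have finite abelianization. If a linear representation of $\Gamma$ over $\kk$ has infinite image, then $\kk$ has characteristic zero, and the identity component of the Zariski closure of the image is semisimple. Its simple factors have the same Cartan--Killing type as those of $\g\otimes\C$.
\item (Weil \cite{Weil}) If a subgroup of $\Bir(X)$ has bounded degrees, then a birational map $X\dashrightarrow X'$ conjugates it into an algebraic group, of finite type over $\kk$, which acts faithfully and regularly on $X'$. For this formulation, see \cite{Can14} in the complex case and \cite{RUS} in general.
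\end{enumerate}

\section{Kernels of several variables}
\subsection{The Cotlar formula for $d$-kernels}

In this subsection, $K$ is a continuous $d$-kernel on a separable metric space $\Omega$. The maps $u_c$ of \eqref{gram} are then continuous. For a finite real measure $\nu$ on $\Omega$ and $c\in\Omega^{d-2}$, we set
$$T_c\nu=\int u_c(a)\,d\nu(a).$$
The norm $\|T_c\nu\|$ is a continuous symmetric function of $c$.

\begin{prop}\label{cot}
Let $d\geq3$, $c\in\Omega^{d-3}$ and $b\in\Omega$. Then
\begin{equation}\label{cotlar}
\|T_{c,b}\,\nu\|^2=\int\big\langle T_{c,a}\,\nu,\ u_{c,a}(b)\big\rangle\,d\nu(a).
\end{equation}
In particular, $\|T_{c,b}\,\nu\|^2\leq\int\|T_{c,a}\,\nu\|\,d|\nu|(a)$.
\end{prop}
\begin{proof}
Both $\langle u_{c,b}(a'),u_{c,b}(a)\rangle$ and $\langle u_{c,a}(a'),u_{c,a}(b)\rangle$ are equal to $K(a',a,b,c)$. Integrate in $a'$ and $a$.
\end{proof}

\begin{rem}
To compare with \eqref{MR}, let $K$ be an invariant $3$-kernel on a discrete group. Let $M_i$ be the Fourier multipliers whose symbols are the coordinates of $u_e$ in an orthonormal basis. The equality used above becomes $\langle u_e(g),u_e(h)\rangle=\langle u_e(g^{-1}),u_e(g^{-1}h)\rangle$. For $x$ in the group algebra, this says that
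$$\sum_i (M_ix)^*(M_ix)=\sum_i M_i\big(M_i(x^*)\,x\big).$$
\end{rem}

The iteration of \eqref{cotlar} will end with the following form of the $L^2$ smoothing property of the Radon transform. We write $Q=[1,2]^d$.

\begin{lemma}\label{radon}
Let $V\subset\R^d$ be a subspace of dimension $2$. Let $U$ be a bounded, compactly supported Borel function on $Q\times\R$ with values in a separable Hilbert space. For $z\in\R$, put
$$R(v)=\int_Q\big(U(x,x\cdot v+zx_d)-U(x,x\cdot v)\big)\,dx,\qquad v\in V.$$
Then $\|R\|_{L^2(V)}\leq C_d\,|z|^{\frac12}\|U\|_{L^2(Q\times\R)}$.
\end{lemma}
\begin{proof}
Taking coordinates, we may assume that $U$ is scalar. Let $P$ be the orthogonal projection onto $V$, and let $\hat U$ be the Fourier transform of $U$ in its last variable. For a Schwartz function $f$ on $V$, Plancherel's formula gives
$$\int_VR\,\bar f=\int_Q\int_\R\hat U(x,\theta)\,(e^{2\pi i\theta zx_d}-1)\,\overline{\hat f(\theta Px)}\,d\theta\,dx.$$
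The image under $P$ of the Lebesgue measure on $Q$ has a density bounded in terms of $d$. As $\dim V=2$, we get $\int_Q|\hat f(\theta Px)|^2dx\leq C_d\,\theta^{-2}\|f\|_2^2$. By the Cauchy--Schwarz inequality,
$$\Big|\int_VR\,\bar f\Big|^2\leq C_d\|U\|_2^2\|f\|_2^2\int_\R\min(2,4\pi|\theta z|)^2\,\frac{d\theta}{\theta^2}.$$
The last integral is a constant multiple of $|z|$.
\end{proof}

\begin{thm}\label{holder}
Let $a:Q\times\R\to\Omega$ and $b:Q\to\Omega$ be continuous, and put
$$F(z)=\int_Q\int_QK\big(a(x,x\cdot y+zx_d),b(y),\dots,b(y)\big)\,dx\,dy.$$
Then, with a constant depending only on $d$,
$$|F(z)-F(0)|\leq C_d\,|z|^{2^{1-d}}\qquad\text{for }|z|\leq1.$$
\end{thm}
\begin{proof}
Fix $z$. For $y\in Q$ and $\eps\in\{0,1\}$, let $\mu_y^\eps$ be the law of $a(x,x\cdot y+\eps zx_d)$, where $x$ is uniform in $Q$. Put $\nu_y=\frac12(\mu_y^1-\mu_y^0)$ and $\mu_y=\frac12(\mu_y^1+\mu_y^0)$. Then $\mu_y$ is a probability measure and $|\nu_y|\leq\mu_y$. For $0\leq j\leq d-2$, define
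$$J_j=\int_Q\int_{\Omega^j}\big\|T_{c_1,\dots,c_j,b(y),\dots,b(y)}\,\nu_y\big\|\,d\mu_y(c_1)\cdots d\mu_y(c_j)\,dy,$$
where $b(y)$ is repeated $d-2-j$ times. By \eqref{gram}, $|F(z)-F(0)|\leq 2J_0$. Jensen's inequality and Proposition \ref{cot}, applied to one of the entries $b(y)$, give
$$J_j^2\leq J_{j+1}\qquad(0\leq j<d-2).$$
It remains to show that $J_{d-2}\leq C_d|z|^{1/2}$.

By definition, $J_{d-2}$ is an average, over $x^1,\dots,x^{d-2}\in Q$ and $\eps_1,\dots,\eps_{d-2}\in\{0,1\}$, of the integrals
\begin{equation}\label{last}
\int_Q\|T_{c(y)}\nu_y\|\,dy,\qquad c(y)=\big(a(x^i,x^i\cdot y+\eps_izx^i_d)\big)_{1\leq i\leq d-2}.
\end{equation}
Fix these parameters, and choose a subspace $V$ of dimension $2$ orthogonal to all the $x^i$. Write $y=v+w$ with $v\in V$ and $w\in V^\perp$. Then $c(y)$ depends only on $w$. For fixed $w$, call it $c$ and set
$$U(x,s)=u_c\big(a(x,s+x\cdot w)\big)\,1_{\{|s+x\cdot w|\leq 4d+2\}}.$$
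We have $\|U\|_2^2\leq 8d+4$. In the notation of Lemma \ref{radon}, $T_c\nu_{v+w}=\frac12R(v)$ whenever $v+w\in Q$. By that lemma and the Cauchy--Schwarz inequality, the integral in $v$ in \eqref{last} is at most $C_d|z|^{1/2}$. We conclude by integrating in $w$ over the projection of $Q$.
\end{proof}

\subsection{Invariant kernels on split groups}

Let $d\geq2$. We say that a split simple real Lie algebra $\h$ is \emph{$d$-large} if its rank is at least $d$, or if it is of type $A$, $D$ or $E$ with Coxeter number greater than $d$. Only the first case is needed for Theorem \ref{main}.

Let $H$ be a connected Lie group with finite center and $d$-large Lie algebra $\h$. Fix a norm on $\h$, a split Cartan subalgebra $\aaa$, a system of simple roots, and root vectors $E_\delta$ from a Chevalley basis. Let $H_c$ be the maximal compact subgroup whose Lie algebra is spanned by the $E_\delta-E_{-\delta}$. For a simple root $\alpha$, we put
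$$Z(t)=\exp(tE_\alpha),\qquad N^\pm=\exp\Big(\bigoplus_{\delta>0,\ \delta\neq\alpha}\R E_{\pm\delta}\Big).$$
The groups $N^\pm$ are the unipotent radicals of two opposite parabolic subgroups, and both are normalized by $Z(t)$.

\begin{lemma}\label{factor}
For every simple root $\alpha$, there are continuous maps $g_\pm:\R^{d-1}\to H$ and $n_\pm:\R^{d-1}\times\R^{d-1}\to N^\pm$ such that
$$g_+(y)^{-1}g_-(x)=n_-(x,y)\,Z(-x\cdot y)\,n_+(x,y).$$
\end{lemma}
\begin{proof}
It suffices to construct such maps on $\R^m$ for some $m\geq d-1$.

Assume first that the rank is $m+1\geq d$, and let $\alpha_1,\dots,\alpha_m$ be the other simple roots. The sum of the simple roots in a connected part of the Dynkin diagram is a root. Let $\beta_j^+$ be the sum along the path from $\alpha$ to $\alpha_j$, both ends included. Then $\beta_j^-=\alpha-\beta_j^+$ is a negative root, and $\alpha,\beta_1^-,\dots,\beta_m^-$ is a basis of $\aaa^*$. Put
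$$g_-(x)=\prod_j\exp(x_jE_{\beta_j^-}),\qquad g_+(y)=\prod_j\exp(y_jE_{\beta_j^+}).$$
Let $\ell$ be the linear form on $\aaa^*$ with $\ell(\alpha)=2$ and $\ell(\beta_j^-)=1$, so that $\ell(\beta_j^+)=1$. The roots with $\ell(\delta)>0$ define a unipotent subgroup, which contains $g_-(x)$ and $g_+(y)$. For any fixed order of these roots, its elements are uniquely products $\prod\exp(t_\delta E_\delta)$, and the $t_\delta$ are polynomial coordinates \cite[14.4]{Bor}. We put the negative roots first, then $\alpha$, then the other positive roots. Since $\ell(-\alpha)<0$, we obtain
$$g_+(y)^{-1}g_-(x)=n_-(x,y)\,Z(P(x,y))\,n_+(x,y),$$
where $n_\pm(x,y)\in N^\pm$ and $P$ is a polynomial.

Conjugating by $\exp\aaa$ and using uniqueness, we see that a monomial $x^py^q$ can occur in $P$ only if
$$\alpha=\sum_jp_j\beta_j^-+\sum_jq_j\beta_j^+=\sum_j(p_j-q_j)\beta_j^-+\Big(\sum_jq_j\Big)\alpha.$$
Hence $P=\sum_jc_jx_jy_j$. The Baker--Campbell--Hausdorff formula at order two gives $c_jE_\alpha=[E_{\beta_j^-},E_{\beta_j^+}]\neq0$. It remains to rescale the $x_j$.

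Assume now that $\h$ is of type $A$, $D$ or $E$, with Coxeter number $m+2>d$. There are $2m$ roots $\delta$ with $\delta(\alpha^\vee)=1$ \cite[VI.1.11]{Bou}. They form $m$ pairs $\beta_j^-,\beta_j^+$ with sum $\alpha$. Since $\alpha$ is simple, each pair consists of a negative root and a positive one. The only root with $\delta(\alpha^\vee)\geq2$ is $\alpha$. So the $E_{\beta_j^\pm}$ and $E_\alpha$ span a Heisenberg algebra, whose only non zero brackets come from these pairs. The same formulas for $g_\pm$ give the result after rescaling, with $n_-=g_-(x)$ and $n_+=g_+(y)^{-1}$.
\end{proof}

We call an invariant $d$-kernel $K$ on $H$ \emph{$B$-regular} if
$$K(gk,c)=K(g,c),\qquad |K(ge^W,c)-K(g,c)|\leq B\|W\|$$
for all $g\in H$, $k\in H_c$, $W\in\h$ and $c\in H^{d-1}$. Such a kernel is continuous. Its \emph{symbol} is $\varphi(g)=K(g,e,\dots,e)$. Since $K(a,b,\dots,b)=\varphi(b^{-1}a)$, the symbol is bi-invariant under $H_c$, and
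\begin{equation}\label{lip}
|\varphi(e^Wge^{W'})-\varphi(g)|\leq dB\,(\|W\|+\|W'\|).
\end{equation}
For the rest of this subsection, $K$ is $B$-regular, $\eta=2^{1-d}/6$, and the constants $C$ depend only on $H$, on $d$ and on the choices made above. The \emph{depth} of $\la\in\aaa$ is the minimum of $\delta(\la)$ over the simple roots $\delta$.

\begin{lemma}\label{move}
Let $\la,\la'\in\aaa$ have depth at least $\Delta\geq0$. If $\la-\la'\in\R\alpha^\vee$ for a simple root $\alpha$, then
$$|\varphi(e^\la)-\varphi(e^{\la'})|\leq C(1+B)e^{-\eta\Delta}.$$
\end{lemma}
\begin{proof}
Put $\tau=\alpha(\la)/2$ and $\la_0=\la-\tau\alpha^\vee$. The point $\la_0$ is the projection of both $\la$ and $\la'$ on $\ker\alpha$. So it suffices to compare $\varphi(e^\la)$ with $\varphi(e^{\la_0})$. Let $s_\alpha$ be the reflection associated with $\alpha$, and set
$$T=\frac12\Big(\la+\frac\Delta6\alpha^\vee\Big),\qquad T'=s_\alpha T.$$
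Then $\alpha(T)=\tau+\Delta/6$ and $T+T'=\la_0$. As the Cartan integers are at least $-3$, the depth of $T$ is at least $\Delta/4$. Since $s_\alpha$ permutes the positive roots other than $\alpha$,
\begin{equation}\label{contract}
\delta(T)\geq\Delta/4\quad\text{and}\quad\delta(T')\geq\Delta/4\qquad\text{for }\delta>0,\ \delta\neq\alpha.
\end{equation}

Write $x=(x',x_d)$ and $y=(y',y_d)$ for points of $Q$, and define
$$a(x,s)=g_-(x'/x_d)\,Z(s/x_d)\,e^{T'},\qquad b(y)=g_+(y')\,Z(y_d)\,e^{-T}.$$
Let $|z|\leq1$. By Lemma \ref{factor}, and because $Z$ normalizes $N^\pm$,
$$b(y)^{-1}a(x,x\cdot y+zx_d)=e^T\,\tilde n_-\,Z(z)\,\tilde n_+\,e^{T'},$$
where $\tilde n_\pm$ stay in fixed compact subsets of $N^\pm$. By \eqref{contract}, the elements $e^T\tilde n_-e^{-T}$ and $e^{-T'}\tilde n_+e^{T'}$ are exponentials of vectors of norm at most $Ce^{-\Delta/4}$. By \eqref{lip}, the function $F$ of Theorem \ref{holder} therefore satisfies
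$$|F(z)-\varphi(e^TZ(z)e^{T'})|\leq CBe^{-\Delta/4}.$$
Now $e^TZ(z)e^{T'}=Z(ze^{\alpha(T)})e^{\la_0}$. Take $z=2\sinh(\tau)e^{-\alpha(T)}$, so that $0\leq z\leq e^{-\Delta/6}$. Theorem \ref{holder} gives
$$|\varphi(Z(2\sinh\tau)e^{\la_0})-\varphi(e^{\la_0})|\leq C(1+B)e^{-\eta\Delta}.$$

The matrix $\left(\begin{smallmatrix}1&2\sinh\tau\\0&1\end{smallmatrix}\right)$ has singular values $e^{\pm\tau}$. Hence $Z(2\sinh\tau)=ke^{\tau\alpha^\vee}k'$ for some $k,k'\in\exp\R(E_\alpha-E_{-\alpha})$. These two elements belong to $H_c$ and commute with $e^{\la_0}$. Thus $\varphi(Z(2\sinh\tau)e^{\la_0})=\varphi(e^\la)$.
\end{proof}

Let $\rho\in\aaa$ be defined by $\delta(\rho)=1$ for all simple roots $\delta$, and put $a_s=e^{s\rho}$.

\begin{thm}\label{ray}
The symbol of a $B$-regular $d$-kernel on $H$ satisfies $\varphi(a_{-s})=\varphi(a_s)$, and
$$|\varphi(a_{s'})-\varphi(a_s)|\leq C(1+B)e^{-\eta s}\qquad\text{for }0\leq s\leq s'.$$
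\end{thm}
\begin{proof}
The longest element of the Weyl group sends $\rho$ to $-\rho$ and has a representative in $H_c$. This gives the first assertion.

For the second we may assume that $s$ is large, since $0\leq\varphi\leq1$. The simple coroots form a basis of $\aaa$. So if $s'\leq s+1$, we can go from $s\rho$ to $s'\rho$ by one step of bounded length along each of them. The intermediate points have depth at least $s-C$, and Lemma \ref{move} gives the estimate. The general case follows by summing a geometric series.
\end{proof}

\section{Lattices}

Choose a Borel fundamental domain $\mathcal F\subset G$ for the left action of $\Gamma$, and normalize the Haar measure $\mu$ so that $\mu(\mathcal F)=1$. Define $\pi:G\to\Gamma$ by $\pi(\gamma\omega)=\gamma$ for $\omega\in\mathcal F$. The integral over $\mathcal F$ of a left $\Gamma$-invariant function is its integral over $\Gamma\backslash G$. It is therefore unchanged by right translations.

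\subsection{Boundedness of hyperbolic kernels}

Theorem \ref{ray} will only give a bound in probability along one flow. The next lemma shows that this is enough. Its proof is a version of Hopf's argument; compare with the coarse metric ergodicity of \cite{BCFS}.

\begin{lemma}\label{hopf}
Let $\dist$ be a left invariant pseudo-metric on $\Gamma$. Let $a_s=e^{s\rho}$, where $\rho\in\g$ is non zero and $\operatorname{ad}\rho$ is diagonalizable over $\R$. Assume that, for some $M$,
\begin{equation}\label{tight}
\mu\{\omega\in\mathcal F;\ \dist(\pi(\omega),\pi(\omega a_s))>M\}\leq\frac1{10}\qquad\text{for all }s\in\R.
\end{equation}
Then $\dist$ is bounded.
\end{lemma}
\begin{proof}
Let $U^\pm$ be the group of all $u\in G$ such that $a_{\mp s}ua_{\pm s}\to e$ as $s\to+\infty$. The eigenspaces of $\operatorname{ad}\rho$ with non zero eigenvalue generate an ideal of $\g$. Hence $U^+$ and $U^-$ generate $G$.

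For $\omega\in G$ and $\gamma\in\Gamma$, put
$$p_T^\pm(\omega,\gamma)=\frac1T\int_0^T1_{\{\dist(\gamma,\pi(\omega a_{\pm s}))\leq M\}}\,ds.$$
Choose $T_n\to\infty$ such that $p_{T_n}^\pm(\cdot,\gamma)$ has a weak-$*$ limit $p^\pm(\cdot,\gamma)$ in $L^\infty(G)$, for every $\gamma$ and both signs. For each choice of the other parameters, the following hold for almost every $\omega$:
\begin{enumerate}[(i)]
\item $p^\pm(\gamma'\omega,\gamma'\gamma)=p^\pm(\omega,\gamma)$ and $p^\pm(\omega a_s,\gamma)=p^\pm(\omega,\gamma)$;
\item $p^\pm(\omega,\gamma)+p^\pm(\omega,\gamma')\leq1$ if $\dist(\gamma,\gamma')>2M$;
\item $p^\pm(\omega u,\gamma)=p^\pm(\omega,\gamma)$ if $u\in U^\pm$.
\end{enumerate}
The first two are immediate. For (iii), let $\theta(g)=\mu\{\omega\in\mathcal F;\ \omega g\notin\mathcal F\}$. This tends to $0$ as $g\to e$, by continuity of translations in $L^1(G)$. On every set $\gamma'\mathcal F$, the $L^1$ distance between $p_T^\pm(\cdot\,u,\gamma)$ and $p_T^\pm(\cdot,\gamma)$ is at most $\frac1T\int_0^T\theta(a_{\mp s}ua_{\pm s})\,ds$, which tends to $0$.

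Put $S^\pm(\omega)=\{\gamma;\ p^\pm(\omega,\gamma)>\frac12\}$. By (ii), these sets have diameter at most $2M$ almost everywhere. By \eqref{tight}, $\int_{\mathcal F}p^\pm(\omega,e)\,d\omega\geq\frac9{10}$. So $e\in S^+(\omega)\cap S^-(\omega)$ on a subset of $\mathcal F$ of measure at least $\frac35$. By (i), the set where $S^+\cap S^-\neq\emptyset$ is invariant, up to null sets, under $\Gamma$ on the left and under $(a_s)$ on the right. By Moore's theorem (B), it is conull. Let $q(\omega)$ be the first element of $S^+(\omega)\cap S^-(\omega)$ in a fixed enumeration of $\Gamma$, and put
$$\Lambda(g)=\operatorname*{ess\,sup}_{\omega\in G}\ \dist(q(\omega),q(\omega g)).$$

The function $\Lambda$ is symmetric and subadditive, and it is measurable by Fubini's theorem. By (i) and (iii), it is at most $2M$ on $U^+$, on $U^-$ and on $(a_s)$. In particular it is finite everywhere. Some set $\{\Lambda\leq n\}$ then has positive measure. By Steinhaus's theorem, $\Lambda$ is bounded near $e$, hence on compact sets.

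The element $\rho$ lies in a Cartan subspace $\aaa_G$ of $\g$. The Weyl group acts irreducibly on $\aaa_G$, so $\aaa_G$ has a basis of conjugates of $\rho$. Therefore $\Lambda$ is bounded on $\exp\aaa_G$. By the Cartan decomposition, it is bounded on $G$, say by $M'$.

By Fubini's theorem, there is $\omega_0$ such that $\dist(q(\omega_0),q(\omega))\leq M'$ for almost every $\omega$. Moreover, for almost every $\omega$ and all $\gamma$, both $q(\gamma\omega)$ and $\gamma q(\omega)$ belong to $S^+(\gamma\omega)$. As $\Gamma$ is countable, we find $\omega$ such that
$$\dist(q(\omega_0),\gamma q(\omega))\leq M'+2M\qquad\text{for all }\gamma\in\Gamma.$$
The elements $\gamma q(\omega)$ exhaust $\Gamma$, so $\dist$ is bounded.
\end{proof}

\begin{thm}\label{Td}
Let $d\geq2$. Assume that $r\geq d$, or more generally that $\g$ contains a $d$-large subalgebra. Then every invariant hyperbolic kernel of $d$ variables on $\Gamma$ is bounded.
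\end{thm}
\begin{proof}
By (A), $\g$ contains a $d$-large subalgebra $\h$ in both cases. Let $H$ be the corresponding analytic subgroup of $G$. It has finite center, because $G$ does and the adjoint image of $H$ is a connected linear semisimple group. We use the notation of Section 3.2. Since $\h$ is split, $\operatorname{ad}\rho$ is diagonalizable over $\R$ on $\g$.

Let $D$ be the kernel, and let $\dist$ be the invariant pseudo-metric of Lemma \ref{hyp}. We induce $D^{-t}$ to $G$, as is usual for multipliers (see \cite{LdlS}). Fix a smooth, compactly supported probability density $\chi$ on $G$ which is left invariant under $H_c$. Let $\omega,h_1,\dots,h_d$ be independent random elements of $G$, where $\omega$ is uniform in $\mathcal F$ and each $h_i$ has density $\chi$. For $t>0$, put
$$K_t(g_1,\dots,g_d)=\E\,D\big(\pi(\omega g_1h_1),\dots,\pi(\omega g_dh_d)\big)^{-t}.$$

This function is symmetric, with values in $[0,1]$. Freeze $\omega$ and the $g_i,h_i$ with $i\geq3$. By Lemma \ref{hyp} (i), the integrand has the form $\langle u(g_1h_1),u(g_2h_2)\rangle$. Its average over $h_1,h_2$ is positive semidefinite in $(g_1,g_2)$. So $K_t$ is a $d$-kernel. It is invariant, because the integrand is a left $\Gamma$-invariant function of $\omega$. A change of variable gives
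$$|K_t(g_1g,c)-K_t(g_1,c)|\leq\|\chi(g^{-1}\,\cdot)-\chi\|_{L^1(G)}.$$
Hence the restriction of $K_t$ to $H$ is $B$-regular, with $B$ independent of $t$.

Let $\varphi_t$ be its symbol. As $t$ decreases to $0$, $\varphi_t$ increases to $1$, uniformly on compact sets by Dini's theorem. The bound of Theorem \ref{ray} does not depend on $t$, so
\begin{equation}\label{unif}
\lim_{t\to0}\ \inf_{s\in\R}\varphi_t(a_s)=1.
\end{equation}

Consider the non negative random variables
\begin{align*}
\xi_s&=\log D\big(\pi(\omega a_sh_1),\pi(\omega h_2),\dots,\pi(\omega h_d)\big),\\
\xi_s'&=\log D\big(\pi(\omega a_s),\pi(\omega),\dots,\pi(\omega)\big),\\
\xi_s''&=\log D\big(\pi(\omega),\pi(\omega a_s),\dots,\pi(\omega a_s)\big).
\end{align*}
We have $\E e^{-t\xi_s}=\varphi_t(a_s)$, so the probability that $\xi_s>1/t$ is at most $2(1-\varphi_t(a_s))$. By \eqref{unif}, the family $(\xi_s)_{s\in\R}$ is bounded in probability. Next,
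$$|\xi_s-\xi_s'|\leq\dist(\pi(\omega a_sh_1),\pi(\omega a_s))+\sum_{i\geq2}\dist(\pi(\omega h_i),\pi(\omega)).$$
Each term on the right is finite, with a law independent of $s$. Hence $(\xi_s')$ is bounded in probability. So is $(\xi_s'')$, because $\xi_s''$ has the same law as $\xi_{-s}'$.

Lemma \ref{hyp} (ii) now gives \eqref{tight} for some $M$, and $\dist$ is bounded by Lemma \ref{hopf}. The theorem follows, since
$$\log D(\gamma_1,\dots,\gamma_d)\leq\log D(e,\dots,e)+\sum_i\dist(\gamma_i,e).\qedhere$$
\end{proof}

\subsection{Birational actions}

\begin{corollary}\label{degree}
Let $X$ be a variety of dimension $d\geq1$, and let $\sigma:\Gamma\to\Bir(X)$ be a homomorphism. If $d\leq r$, then
$$\sup_{\gamma\in\Gamma}\deg\sigma(\gamma)<\infty.$$
The same holds if $d\geq2$ and $\g$ contains a $d$-large subalgebra.
\end{corollary}
\begin{proof}
For $d=1$ the degree is constant. For $d\geq2$, apply Theorem \ref{Td} to the pull-back by $\sigma$ of the kernel $D_X$ of Lemma \ref{hodge}.
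\end{proof}

Once the degrees are bounded, the conclusion is reached as in \cite{CZ} and \cite{CX}. We need two standard facts from the classification of maximal subalgebras, over an algebraically closed field of characteristic zero. A proper subalgebra of a simple Lie algebra of rank $n$ has codimension at least $n$, with equality only for the stabilizer of a line or of a hyperplane in $\mathfrak{sl}_{n+1}$. In type $D_n$, $n\geq4$, the least codimension is $2n-2$.

\begin{thm}\label{main}
Let $\Gamma$ be a lattice in a connected simple Lie group with finite center, Lie algebra $\g$ and real rank $r\geq2$. Let $X$ be an irreducible variety over an algebraically closed field $\kk$, and let $\sigma:\Gamma\to\Bir(X)$ be a homomorphism with infinite image. Then
$$\dim X\geq r.$$
If $\dim X=r$, then $\kk$ has characteristic zero, $\g$ is $\mathfrak{sl}_{r+1}(\R)$ or $\mathfrak{sl}_{r+1}(\C)$, and a birational map $X\dashrightarrow\PP^r$ conjugates $\sigma(\Gamma)$ into $\PGL_{r+1}(\kk)$.
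\end{thm}
\begin{proof}
Assume that $d=\dim X\leq r$. By Corollary \ref{degree} and (D), after a birational conjugation $\sigma(\Gamma)$ lies in an algebraic group $A$ acting faithfully on a variety $X'$. We may assume that it is Zariski dense in $A$. By Chevalley's theorem, the identity component $A^0$ is an extension of an abelian variety by a linear group. A finite index subgroup of $\Gamma$ maps densely into this abelian variety, and its image is finite by (C). So the abelian variety is trivial and $A$ is linear. By (C) again, $\kk$ has characteristic zero and $A^0$ is a non trivial semisimple group. Its simple factors have the same type as those of $\g\otimes\C$, so their rank is at least $r$.

A torus acting faithfully on $X'$ has generically trivial stabilizers. Hence the rank of $A^0$ is at most $d$. It follows that $d=r$, that $A^0$ is simple of rank $r$, and that $A^0$ has a dense orbit in $X'$. The stabilizer of a point of this orbit has codimension $r$. So $A^0$ is of type $A_r$, and the identity component of the stabilizer is a parabolic subgroup with quotient $\PP^r$. Parabolic subgroups are their own normalizers, so the orbit is $\PP^r$. Being complete and dense, it is all of $X'$. Therefore $A\subset\PGL_{r+1}$.

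Finally, the only simple real Lie algebras of type $A_r$ and real rank $r$ are $\mathfrak{sl}_{r+1}(\R)$ and $\mathfrak{sl}_{r+1}(\C)$.
\end{proof}

\begin{rem}
Every lattice in $\SL_{r+1}(\R)$ or $\SL_{r+1}(\C)$ acts on $\PP^r_\C$ with infinite image, so the bound is attained. In positive characteristic the theorem gives $\dim X\geq r+1$. This is attained by the monomial action of $\SL_{r+1}(\Z)$.
\end{rem}

\begin{corollary}\label{orth}
Let $\Gamma$ be a lattice in the identity component of $\SO(r,r)$, $r\geq4$. If $\Gamma$ acts birationally on $X$ with infinite image, then $\dim X\geq2r-2$. This bound is attained by the smooth quadric in $\PP^{2r-1}_\C$.
\end{corollary}
\begin{proof}
The algebra $\g$ is split of type $D_r$, with Coxeter number $2r-2$. If $\dim X\leq2r-3$, the degrees are bounded by Corollary \ref{degree}. The first paragraph of the preceding proof then provides a simple group of type $D_r$, in characteristic zero, acting non trivially on $X'$. It has an orbit of positive dimension less than $2r-2$, which is impossible.
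\end{proof}

\begin{rem}
For an individual group $G$, one expects the optimal bound to be the least dimension of a flag variety of $\g\otimes\C$. We obtain this value for $\SL_n(\R)$, $\SL_n(\C)$ and $\SO(r,r)$, but not for every group. For $\mathrm{Sp}_{2r}(\R)$, for instance, Theorem \ref{main} gives $\dim X\geq r+1$, while the expected bound is $2r-1$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BCFS} U. Bader, P.-E. Caprace, A. Furman, A. Sisto, \emph{Hyperbolic actions of higher-rank lattices in rank-one factors}, preprint, 2022.

\bibitem{Bor} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem{BT} A. Borel, J. Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES 27 (1965).

\bibitem{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres IV--VI}, Hermann, 1968.

\bibitem{BFH} A. Brown, D. Fisher, S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).

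\bibitem{Can04} S. Cantat, \emph{Version k\"ahl\'erienne d'une conjecture de Robert J. Zimmer}, Ann. Sci. \'Ec. Norm. Sup. 37 (2004).

\bibitem{Can11} S. Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. 174 (2011).

\bibitem{Can14} S. Cantat, \emph{Morphisms between Cremona groups, and characterization of rational varieties}, Compos. Math. 150 (2014).

\bibitem{CC} S. Cantat, Y. de Cornulier, \emph{Commensurating actions of birational groups and groups of pseudo-automorphisms}, J. \'Ec. polytech. Math. 6 (2019).

\bibitem{CX} S. Cantat, J. Xie, \emph{Algebraic actions of discrete groups: the $p$-adic method}, Acta Math. 220 (2018).

\bibitem{CZ} S. Cantat, A. Zeghib, \emph{Holomorphic actions, Kummer examples, and Zimmer program}, Ann. Sci. \'Ec. Norm. Sup. 45 (2012).

\bibitem{Dang} N.-B. Dang, \emph{Degrees of iterates of rational maps on normal projective varieties}, Proc. London Math. Soc. 121 (2020).

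\bibitem{DF} N.-B. Dang, C. Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. 194 (2021).

\bibitem{Des} J. D\'eserti, \emph{Groupe de Cremona et dynamique complexe: une approche de la conjecture de Zimmer}, Int. Math. Res. Not. (2006).

\bibitem{FH} J. Faraut, K. Harzallah, \emph{Distances hilbertiennes invariantes sur un espace homog\`ene}, Ann. Inst. Fourier 24 (1974).

\bibitem{GPX} A. Gonz\'alez-P\'erez, J. Parcet, R. Xia, \emph{Noncommutative Cotlar identities for groups acting on tree-like structures}, arXiv:2209.05298.

\bibitem{dLdlS} T. de Laat, M. de la Salle, \emph{Approximation properties for noncommutative $L^p$-spaces of high rank lattices and nonembeddability of expanders}, J. Reine Angew. Math. 737 (2018).

\bibitem{Laf} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).

\bibitem{LdlS} V. Lafforgue, M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. 160 (2011).

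\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{LU} A. Lonjou, C. Urech, \emph{Actions of Cremona groups on CAT(0) cube complexes}, Duke Math. J. 170 (2021).

\bibitem{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MR} T. Mei, \'E. Ricard, \emph{Free Hilbert transforms}, Duke Math. J. 166 (2017).

\bibitem{MP} N. Monod, P. Py, \emph{Self-representations of the M\"obius group}, Ann. H. Lebesgue 2 (2019).

\bibitem{Moo} C. C. Moore, \emph{Ergodicity of flows on homogeneous spaces}, Amer. J. Math. 88 (1966).

\bibitem{RUS} A. Regeta, C. Urech, I. van Santen, \emph{The structure of algebraic families of birational transformations}, preprint, 2024.

\bibitem{dlS} M. de la Salle, \emph{Kakeya conjecture and high-rank lattice von Neumann algebras}, arXiv:2602.14623.

\bibitem{Weil} A. Weil, \emph{On algebraic groups of transformations}, Amer. J. Math. 77 (1955).

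\end{thebibliography}
\end{document}
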